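# Invariant measures for minimal subshifts over arbitrary countable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an infinite countable group and $K$ a metrizable Choquet simplex. We show that $K$ is the simplex of invariant probability measures of a free minimal subshift of $\{0,1\}^G$, unless $G$ has Kazhdan's property (T) and $K$ is not a Bauer simplex. In that remaining case, by a theorem of Glasner and Weiss, no action of $G$ realizes $K$. In particular, every infinite countable group has a free, minimal, uniquely ergodic subshift. This extends to all countable groups the realization theorem of Cecchi and Cortez for congruent monotileable amenable groups.

## 1. Introduction

When a countable group $G$ acts continuously on a compact metrizable space $X$, the invariant probability measures form a set $\mathcal M(X)$ which is either empty or a metrizable Choquet simplex. The realization problem asks which simplices arise for a given $G$, and whether they arise from minimal subshifts. Downarowicz [D] proved that for $G=\mathbb Z$ all of them do. Cortez and Petite [CP] extended this to residually finite amenable groups, and Cecchi and Cortez [CC] to congruent monotileable amenable groups. The subshifts of [CC] are free on a set of full measure, and free when $G$ is virtually abelian. For general amenable groups, Frej and Huczek [FH1, FH2] showed that every closed face of the simplex of a free Cantor system is the simplex of a minimal one. Their systems need not be subshifts.

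Much less is known without amenability. Weiss [W] and Elek [E] constructed minimal actions with invariant measures for every countable group. Cecchi Bernales, Cortez and Gómez [CCG] constructed Toeplitz subshifts with at least $r$ ergodic measures over residually finite groups. Glasner and Weiss [GW2] asked whether every infinite countable group has a free minimal subshift of $\{0,1\}^G$ with at least one invariant measure. There is also an obstruction: if $G$ has property (T), every nonempty $\mathcal M(X)$ is a *Bauer simplex*, that is, its set of extreme points is closed [GW1].

We first show that, for nonamenable groups, minimality, freeness and a finite alphabet impose no restriction. We write $\cong$ for affine homeomorphism, and all simplices are nonempty.

**Theorem 1.** *Let $G$ be a countable nonamenable group acting continuously on a compact metrizable space $Z$ with $\mathcal M(Z)\neq\emptyset$. There is a free minimal subshift $X\subseteq\{0,1\}^G$ with $\mathcal M(X)\cong\mathcal M(Z)$.*

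The principal result is a complete answer to the realization problem.

**Theorem 2.** *Let $G$ be an infinite countable group and $K$ a metrizable Choquet simplex. The following are equivalent.*

1. *There is a free minimal subshift $X\subseteq\{0,1\}^G$ with $\mathcal M(X)\cong K$.*
2. *There is a continuous action of $G$ on a compact metrizable space $X$ with $\mathcal M(X)\cong K$.*
3. *$G$ does not have property (T), or $K$ is a Bauer simplex.*

Here *free* means that every point has trivial stabilizer. Taking $K$ to be a point answers the question in [GW2], with unique ergodicity in addition. For amenable groups, realization on the Cantor set is a short consequence of [FH2], and the new step is the passage to a free subshift. For nonamenable groups, invariant measures cannot be computed by counting blocks in Følner sets, and most of the paper is devoted to replacing that method.

The paper has four further sections. Section 2 introduces stable sets of invariant measures and shows that all measures outside a stable set can be eliminated by an extension. Section 3 constructs minimal zero-dimensional systems with prescribed simplices. Section 4 develops the coding by two symbols. Section 5 contains the proofs of Theorems 1 and 2.

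## 2. Stable sets of invariant measures

### 2.1. Systems and extensions

Throughout, $G$ is infinite and countable, with unit $e$. A *system* is a nonempty compact metrizable space on which $G$ acts by homeomorphisms, and a *morphism* is a continuous equivariant map. A morphism $X'\to X$ is *faithful* if it induces a bijection $\mathcal M(X')\to\mathcal M(X)$. The shift on $C^G$ is $(gw)(h)=w(hg)$. For $V\subseteq X$ and $x\in X$ we put $V_x=\{g\in G:gx\in V\}$. We write $\mathfrak C=\{0,1\}^{\mathbb N}$.

In a free zero-dimensional system, a greedy procedure along a fine clopen partition gives two standard facts.

- For finite $D\subseteq G\setminus\{e\}$, there is a continuous colouring with $2|D|+1$ colours in which $x$ and $dx$ have different colours for all $x\in X$ and $d\in D$.
- For finite nonempty $W\subseteq G$ and clopen $U$, there is a clopen $A\subseteq U$ such that the sets $Wa$, $a\in A$, are pairwise disjoint and $U\subseteq W^{-1}WA$.

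**Lemma 3.** *Let $X$ be a system and $\emptyset\ne F\subseteq\mathcal M(X)$. Let $\varphi_k:O_k\to C_k$ be countably many continuous maps from open subsets of $X$ to compact metrizable spaces. Let $X_0\subseteq\bigcap_kO_k$ be an invariant Borel set of full measure for every $\mu\in F$. Let $X'$ be the closure in $X\times\prod_kC_k^G$ of*
$$\{(x,(\varphi_k(gx))_{k,g}):x\in X_0\}.$$
*Then every $\mu\in F$ has exactly one invariant lift to $X'$, and this lift is isomorphic to $\mu$. If $X$ is minimal, so is $X'$.*

*Proof.* By continuity of the $\varphi_k$, the fibre over each point of $X_0$ is a single point. This gives the first assertion. If $X$ is minimal, a nonempty closed invariant subset of $X'$ projects onto $X$. It therefore contains these fibres, whose union is dense. ∎

**Lemma 4.** *There is a free minimal zero-dimensional system $B$ with an invariant measure $\beta$ isomorphic to a Bernoulli shift.*

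*Proof.* Every essentially free ergodic measure-preserving action of $G$ has a minimal zero-dimensional model ([W]; see also [Z]). Take such a model of a nontrivial Bernoulli shift. For $s\ne e$, the open set $O_s=\{x:sx\ne x\}$ has full measure. It is a countable disjoint union of clopen sets $D$ with $sD\cap D=\emptyset$. Colouring these greedily gives a continuous $\varphi_s:O_s\to\{1,2,3\}$ with $\varphi_s(sx)\ne\varphi_s(x)$. Apply Lemma 3. The inequality passes to the closure, so the extension is free. ∎

### 2.2. Stable sets

An *almost invariant sequence* in $F\subseteq\mathcal M(X)$ is a sequence of probability measures $\xi_j\mu_j$, where $\mu_j\in F$ and the densities $\xi_j\ge 0$ satisfy
$$\|\xi_j\circ g-\xi_j\|_{L^1(\mu_j)}\to0\qquad\text{for every } g\in G.$$
Its weak\* limit points are invariant. A nonempty closed convex set $F\subseteq\mathcal M(X)$ is **stable** if it contains the limit points of all almost invariant sequences in $F$. For example, $\mathcal M(X)$ is stable when it is nonempty.

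**Proposition 5.** *Let $X$ be a zero-dimensional system and let $F\subseteq\mathcal M(X)$ be stable. There are a zero-dimensional system $X'$ and a morphism $\pi:X'\to X$ such that $\pi_*$ is an affine homeomorphism from $\mathcal M(X')$ onto $F$. If $X$ is minimal, so is $X'$.*

The first step of the proof is the duality familiar from the study of invariant means on $L^\infty$ [R, S].

*Proof.* For finite $S\subseteq G$ and $h=(h_s)_{s\in S}:X\to\mathbb R^S$, write $\operatorname{div}h=\sum_s(h_s\circ s-h_s)$. Fix a locally constant $f$ with $\max_{\mu\in F}\mu(f)<0$.

*Step 1. There are a finite symmetric $S\ni e$ and $C>0$ such that, for each $\mu\in F$, some Borel $h:X\to[-C,C]^S$ satisfies $f+\operatorname{div}h\le0$ $\mu$-a.e.*

Suppose that this fails for $S$, $C$ and $\mu$. The functions $f+\operatorname{div}h$ form a weak\* compact convex subset of $L^\infty(\mu)$ which misses the cone of nonpositive functions. Separation gives a probability density $\xi$ with
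$$\int f\xi\,d\mu>C\sum_{s\in S}\|\xi\circ s-\xi\|_1 .$$
Failure for all $S$ and $C$ thus gives an almost invariant sequence in $F$ whose limit points $m$ satisfy $m(f)\geq0$. This contradicts stability.

*Step 2.* Put $\varepsilon_k=1-2^{-k}$. We construct decreasing clopen sets $N_k$ with $\sup_F\mu(N_k)\le2^{-k}$, and locally constant maps $h^k:X\to[-C,C]^S$ with $h^{k+1}=h^k$ off $N_k$, such that:

> $(*_k)$ for each $\mu\in F$, some Borel $h:X\to[-C,C]^S$ equals $h^k$ off $N_k$ and satisfies $f+\operatorname{div}h\le\varepsilon_k$ $\mu$-a.e.

Start with $N_0=X$ and $h^0=0$. Assume $(*_k)$, put $\eta=2^{-k-2}$, and choose an integer $R\geq2C|S|/\eta$. Let $\mathcal H$ be the convex set of locally constant maps $X\to[-C,C]^S$ that equal $h^k$ off $N_k$. By $(*_k)$ and approximation in $L^1(\mu)$,
$$\inf_{h'\in\mathcal H}\int(f+\operatorname{div}h'-\varepsilon_k)_+\,d\mu=0\qquad(\mu\in F).$$
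The integral is convex in $h'$, and affine and continuous in $\mu$. By the minimax theorem it can be made uniformly small on $F$. Hence there is $h^{k+1}\in\mathcal H$ such that the clopen set
$$D=\{f+\operatorname{div}h^{k+1}>\varepsilon_k+\eta\}$$
satisfies $\sup_F\mu(S^RD)\le2^{-k-1}$. Put $N_{k+1}=N_k\cap S^RD$ and $\phi=(1-\operatorname{dist}(\cdot,D)/R)_+$, where $\operatorname{dist}(x,D)=\inf\{j:x\in S^jD\}$.

Given $\mu$ and $h$ as in $(*_k)$, let $\tilde h=(1-\phi)h^{k+1}+\phi h$. Then $\tilde h=h^{k+1}$ off $N_{k+1}$. Since $|\phi\circ s-\phi|\le1/R$ for $s\in S$, and $\phi=1$ on $D$, we have a.e.
$$f+\operatorname{div}\tilde h\le(1-\phi)(f+\operatorname{div}h^{k+1})+\phi\,(f+\operatorname{div}h)+2C|S|/R\le\varepsilon_k+2\eta=\varepsilon_{k+1}.$$
This proves $(*_{k+1})$.

*Step 3.* The $h^k$ define a locally constant map $h^f$ on the open set $X\setminus\bigcap_kN_k$. For every $\mu\in F$, this set has full measure and $f+\operatorname{div}h^f\le1$ a.e. Factor $h^f$ as a locally constant map $\varphi_f$ into $\mathfrak C$ followed by a continuous surjection $\mathfrak C\to[-C,C]^S$.

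Do this for each of the countably many rational-valued locally constant $f$ with $\max_F\mu(f)<0$. Apply Lemma 3 to the maps $\varphi_f$, with $X_0$ the set of points along whose orbits all the $h^f$ are defined and all the inequalities hold. On $X'$, each $h^f$ extends continuously and $f\circ\pi+\operatorname{div}h^f\le1$ everywhere. Thus $\pi_*\mu'(f)\le1$ for every $\mu'\in\mathcal M(X')$ and every such $f$. The Hahn–Banach theorem gives $\pi_*\mu'\in F$, and Lemma 3 gives the remaining assertions. ∎

### 2.3. Kernels over nonamenable groups

In this subsection $G$ is nonamenable. By Følner's criterion we can fix, for the rest of the paper, a finite symmetric $S_0\ni e$ with
$$|S_0E|\ge2|E|\qquad\text{for all finite }E\subseteq G.\tag{2.1}$$
Taking inverses, we also have $|ES_0|\geq 2|E|$.

For a bounded Borel function $\phi$ on a system $X$, put
$$\|\phi\|_*=\sup\ \limsup_j\int|\phi|\,\xi_j\,d\mu_j,$$
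the supremum being over almost invariant sequences in $\mathcal M(X)$. This seminorm is $G$-invariant. It does not increase under pullback by a morphism, as one sees by taking conditional expectations of the $\xi_j$.

A *kernel* from $X$ to $Y$ is an equivariant Borel map $x\mapsto\kappa_x\in\operatorname{Prob}(Y)$. For $\mu\in\mathcal M(X)$ it gives a measure $\mu\otimes\kappa$ on $X\times Y$, with second marginal $\mu\kappa\in\mathcal M(Y)$.

- The kernel is **tame** if $x\mapsto\kappa_x(f)$ lies in the $\|\cdot\|_*$-closure of $C(X)$ for every $f\in C(Y)$. It suffices to check this on a set with dense linear span.
- The kernel is **tempered** if, for each $\mu\in\mathcal M(X)$, the representation $L^2(\mu\otimes\kappa)\ominus L^2(\mu)$ embeds in an orthogonal sum $\bigoplus_D\mathcal H_D$, indexed by the nonempty finite sets $D\subseteq G$, in which $\eta\mapsto\eta\circ g$ maps $\mathcal H_D$ onto $\mathcal H_{Dg}$.

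A kernel that adjoins conditionally independent coordinates indexed by $G$ is tempered: take $\mathcal H_D$ to be, fibrewise, the tensor product over $D$ of the spaces of functions with mean zero.

**Lemma 6.** *Let $\kappa$ be a tame tempered kernel from $X$ to $Y$, and let $F\subseteq\mathcal M(X)$ be stable. Then $\mu\mapsto\mu\kappa$ is continuous and $\{\mu\kappa:\mu\in F\}$ is stable. In particular, if $\mathcal M(X)\neq\emptyset$ and an invariant measure $\zeta$ on another system is a measurable factor of a Bernoulli shift, then $\{\mu\times\zeta:\mu\in\mathcal M(X)\}$ is stable.*

*Proof.* If an almost invariant sequence $\xi_j\mu_j$ converges to $\mu$, tameness gives
$$\int\kappa_x(f)\,\xi_j(x)\,d\mu_j(x)\to\mu\kappa(f)\qquad(f\in C(Y)).\tag{2.2}$$
The case $\xi_j=1$ proves continuity.

To a unit vector $\eta\in\bigoplus_D\mathcal H_D$ associate the probability vector $\psi_\eta(g)=\sum_{D\ni g}\|\eta_D\|^2/|D|$ on $G$. Then $\|\psi_\eta-\psi_{\eta'}\|_1\le2\|\eta-\eta'\|$, and $\psi_{\eta\circ s}(g)=\psi_\eta(gs^{-1})$. Applying $|ES_0|\ge 2|E|$ to the level sets of $\psi_\eta$ yields
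$$\|\eta\|\le2\sum_{s\in S_0}\|\eta\circ s-\eta\|.\tag{2.3}$$

Now let $\xi_j\cdot(\mu_j\kappa)$ be almost invariant, with $\mu_j\in F$, and regard $\xi_j$ as a function on $X\times Y$. The unit vectors $\xi_j^{1/2}$ are almost invariant. By (2.3), their distance to $L^2(\mu_j)$ tends to zero. Hence there are probability densities $\xi_j'$ on $X$ with $\|\xi_j-\xi_j'\|_1\to0$. The sequence $\xi'_j\mu_j$ is almost invariant, so its limit points lie in $F$. Now (2.2) proves stability.

For the last assertion, use the kernel $x\mapsto\delta_x\times\zeta$. ∎

The next lemma allows us to prescribe symbols on sparse finite islands without losing tameness.

**Lemma 7.** *Let $X$ be a free zero-dimensional system. Suppose that for $n=1,2,\dots$ we choose in turn a point $x_n$, a finite set $J_n\subseteq G$, and a clopen neighbourhood $C_n$ of $x_n$. If each $C_n$ is sufficiently small, depending on the choices preceding it, then*
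$$L_n=\bigcup_{k\ge n}J_kC_k\qquad\text{satisfies}\qquad\|\mathbf 1_{L_n}\|_*\le|S_0|/n .$$

*Proof.* Join $x$ to $x'$ when $x'\in S_0^2x$. We arrange that the components of $\Lambda_n=\bigcup_{k\le n}S_0^kJ_kC_k$ have bounded size. Suppose that those of $\Lambda_{n-1}$ have at most $m$ points, and put $D=S_0^nJ_n$. Take $C_n$ so small that the sets $S_0^{2m+2}Dc$, $c\in C_n$, are pairwise disjoint. Then a component of $\Lambda_n$ meeting $Dc$ is contained in $S_0^{2m}Dc$, as required.

Let $\mu\in\mathcal M(X)$ and let $E\subseteq\Lambda_n$ be Borel. As $E'$ ranges over the components of $E$, the finite sets $S_0E'$ partition $S_0E$. By (2.1) and invariance, $\mu(S_0E)\ge2\mu(E)$. Passing to increasing unions and then to level sets, we obtain
$$\|\psi\|_1\le\sum_{s\in S_0}\|\psi\circ s-\psi\|_1$$
for every nonnegative $\psi\in L^1(\mu)$ vanishing off $\bigcup_n\Lambda_n$. Apply this to $\psi=\xi\,(1-\operatorname{dist}(\cdot,L_n)/n)_+$, where $\xi$ is a probability density and distance is measured with $S_0$. We get
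$$\int_{L_n}\xi\,d\mu\le\sum_{s\in S_0}\|\xi\circ s-\xi\|_1+|S_0|/n.\qquad∎$$

## 3. Prescribed simplices and minimal actions

### 3.1. Groups without property (T)

We use the following result of [GW1]: if $G$ does not have property (T), the ergodic measures are dense in $\mathcal M(\{0,1\}^G)$. The generic uniqueness of minimizing measures used in the next proof goes back to Mañé [M].

**Lemma 8.** *If $G$ does not have property (T), there is a zero-dimensional system $Z$ with a unique invariant measure $\nu$, and with clopen sets $B_n$ such that $\nu(B_n)\to1/2$ and $\nu(gB_n\triangle B_n)\to0$ for every $g\in G$.*

*Proof.* Exhaust $G$ by finite sets $G_n$. Take ergodic measures $\rho_n$ on $\{0,1\}^G$ close to the average of the point masses at the two constant configurations. By the mean ergodic theorem, we can choose them, together with finitely supported probability vectors $a_n$ on $G$, so that
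$$\Phi_n(z)=\sum_{g\in G_n}|z(g)-z(e)|+\Big|\sum_ha_n(h)z(h)-\tfrac12\Big|\qquad\text{satisfies}\qquad\rho_n(\Phi_n)<1/n .$$

Write points of $\mathfrak C^G$ as $z=(z_n)_{n\geq 1}$, with $z_n\in\{0,1\}^G$. Let $(f_k)$ enumerate the finite products of coordinates $z_n(g)$. Consider
$$\Psi(z)=\sum_n\lambda_n\Phi_n(z_n)+\sum_kc_kf_k(z),\qquad c_k\in[0,\delta_k].$$
Choose first the $\lambda_n>0$, and then the $\delta_k>0$, so small that the following hold.

- If the terms of $\Psi$ are listed as $\psi_i$, with $\psi_i$ depending only on $z|_{W_i}$ for a finite nonempty $W_i\subseteq G$, then $\sum_i|W_i|\,\|\psi_i\|_\infty<\infty$.
- For each $n$, the sum of the $\delta_k$ for which $f_k$ involves $z_n$ is at most $\lambda_n/n$.

The minimum of $\mu(\Psi)$ over $\mathcal M(\mathfrak C^G)$ is concave in each $c_k$. By Fubini's theorem, for almost every $(c_k)$ it has a partial derivative in every $c_k$. All minimizers then agree on every $f_k$. Fix such a $(c_k)$, and let $\nu$ be the unique minimizer.

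Compare $\nu$ with the measure obtained by replacing $z_n$ with an independent sample of $\rho_n$. This gives $\nu(\Phi_n(z_n))\le2/n$. So the sets $B_n=\{z_n(e)=1\}$ have the required properties. By Proposition 5, it remains to show that $\{\nu\}$ is stable.

Let $D\subseteq\mathfrak C^G$ be Borel, and let $z,z'$ be independent with law $\nu$. Put $z''(g)=z'(g)$ if $gz\in D$, and $z''(g)=z(g)$ otherwise. The law of $z''$ is invariant. If $\mathbf 1_D(gz)=\mathbf 1_D(z)$ for all $g\in W_i$, then $\psi_i(z'')$ equals $\psi_i(z')$ when $z\in D$, and $\psi_i(z)$ when $z\notin D$. Since $\nu$ is minimizing,
$$\int_D\Psi\,d\nu\le\nu(D)\,\nu(\Psi)+2\sum_i\|\psi_i\|_\infty\sum_{g\in W_i}\|\mathbf 1_D\circ g-\mathbf 1_D\|_1 .$$
Integrating over the level sets of a probability density $\xi$ gives
$$\int\Psi\xi\,d\nu\le\nu(\Psi)+2\sum_i\|\psi_i\|_\infty\sum_{g\in W_i}\|\xi\circ g-\xi\|_1 .$$
Along an almost invariant sequence, the last sum tends to zero by dominated convergence. Every limit point is therefore a minimizer, and equals $\nu$. ∎

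Fix $(Z,\nu)$ as in Lemma 8. Let $\Delta$ be the simplex of probability vectors in $\mathbb R^d$, with vertices $v_1,\dots,v_d$ and the $\ell^1$ metric. Write $\bar p$ for the constant configuration with value $p$. Define affine maps between $\mathcal M(Z\times\Delta^G)$ and $\Delta$ by
$$\operatorname{bar}(\mu)=\int u(e)\,d\mu(z,u),\qquad\iota(p)=\nu\times\sum_ip_i\,\delta_{\bar v_i}.$$
Thus $\operatorname{bar}(\iota(p))=p$.

**Lemma 9.** *Let $M:\Delta'\to\Delta$ be an affine map between finite-dimensional simplices, let $\mathcal F\subseteq C(Z\times\Delta^G)$ be finite, and let $\varepsilon>0$. There is a morphism $\Theta:Z\times\Delta'^G\to Z\times\Delta^G$ such that*
$$|\Theta_*\mu(f)-\iota(M\operatorname{bar}(\mu))(f)|\le\varepsilon\qquad(f\in\mathcal F,\ \mu\in\mathcal M(Z\times\Delta'^G)).$$

*Proof.* By unique ergodicity, an invariant measure on $Z\times C^G$ carried by the constant configurations is a product with first factor $\nu$. We use this twice.

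First, for $N$ a power of $2$, there are continuous maps $U:Z\to\{1,\dots,N\}$ for which the law of $(z,(U(gz))_g)$ is arbitrarily close to $\nu\times\frac1N\sum_j\delta_{\bar j}$. Indeed, the observation shows that the law of $(z,(\mathbf 1_{B_n}(gz))_g)$ tends to $\nu\times\frac12(\delta_{\bar0}+\delta_{\bar1})$. So we may combine $\log_2N$ of the sets $B_n$, choosing large indices one after another.

For $p\in\Delta$ define $\sigma(p,j)\in\Delta$, continuously in $p$, by
$$\sigma(p,j)_i=N\cdot\operatorname{length}\Big(\big[\tfrac{j-1}N,\tfrac jN\big]\cap[p_1+\dots+p_{i-1},\,p_1+\dots+p_i]\Big).$$
This is a vertex for all but at most $d$ values of $j$, and it equals $v_i$ for at most $Np_i$ values. So $\frac1N\sum_j\delta_{\sigma(p,j)}$ is within $2d/N$ in norm of $\sum_ip_i\delta_{v_i}$. Put
$$\Sigma(z,w)=\big(z,(\sigma(Mw(g),U(gz)))_g\big).$$
Taking $N$ large and then choosing $U$ as above, we obtain, uniformly in $p$ by compactness,
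$$|\Sigma_*(\nu\times\delta_{\bar p})(f)-\iota(Mp)(f)|\le\varepsilon/2\qquad(p\in\Delta',\ f\in\mathcal F).\tag{3.1}$$

Next we average. Let $a$ be a finitely supported symmetric probability vector on $G$ with $a(e)\ge1/2$. In any measure-preserving action, the operator $P\phi=\sum_ha(h)\,\phi\circ h$ satisfies $0\le P\le1$ on $L^2$. Hence
$$a(s)\|(P^m\phi)\circ s-P^m\phi\|_2^2\le2\langle(1-P)P^{2m}\phi,\phi\rangle\le\|\phi\|_2^2/m .$$
Consequently there are finitely supported probability vectors $a_k$ such that the morphisms
$$\Pi_k(z,u)=\Big(z,\big(\textstyle\sum_ha_k(h)u(hg)\big)_g\Big)$$
have the following property: for any invariant measures $\mu_k$, all limit points of $\Pi_{k*}\mu_k$ are carried by the constant configurations. These limit points have the form $\int\nu\times\delta_{\bar p}\,d\lambda(p)$. Moreover, $\Pi_k$ preserves $\operatorname{bar}$. By (3.1) and compactness, $\Theta=\Sigma\circ\Pi_k$ works for large $k$. ∎

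**Proposition 10.** *If $G$ does not have property (T), every metrizable Choquet simplex $K$ is affinely homeomorphic to $\mathcal M(X)$ for some system $X$.*

*Proof.* By [LL], $K\cong\varprojlim(\Delta_n,M_n)$ for finite-dimensional simplices $\Delta_n$ and affine maps $M_n:\Delta_{n+1}\to\Delta_n$. These maps are $\ell^1$-contractions. We use an approximate intertwining.

Put $Y_n=Z\times\Delta_n^G$, and fix a dense sequence in the unit ball of each $C(Y_n)$. Choose $\Theta_n:Y_{n+1}\to Y_n$ inductively by Lemma 9, with $\varepsilon=2^{-n}$. Let $\mathcal F$ consist of the functions $\sum_i\pm u(e)_i$ and the pullbacks to $Y_n$ of the first $n$ terms of the sequences for $Y_1,\dots,Y_n$. Let $X=\varprojlim(Y_n,\Theta_n)$, so that $\mathcal M(X)=\varprojlim\mathcal M(Y_n)$.

For $\mu=(\mu_n)\in\mathcal M(X)$ put $q_n=\operatorname{bar}(\mu_n)$. Then $\|q_n-M_nq_{n+1}\|\le2^{-n}$. Hence
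$$\hat q_n=\lim_mM_n\cdots M_{m-1}q_m$$
exists uniformly in $\mu$, and $\|\hat q_n-q_n\|\le2^{1-n}$. The map $\mu\mapsto(\hat q_n)\in K$ is continuous and affine.

If $f$ belongs to one of the dense sequences, then $|\mu(f)-\iota(\hat q_n)(f)|\le2^{1-n}$ for all large $n$. So the map is injective.

Given $(p_n)\in K$, push $\iota(p_m)$ down to $Y_n$ for $n\le m$, and take a diagonal limit as $m\to\infty$. This gives $\mu\in\mathcal M(X)$ with $\|q_n-p_n\|\le2^{1-n}$ for all $n$, whence $(\hat q_n)=(p_n)$. ∎

### 3.2. Construction of minimal systems

The next construction is modelled on the almost one-to-one extensions of Furstenberg and Weiss [FW].

**Proposition 11.** *Let $G$ be nonamenable and let $Z$ be any system with $\mathcal M(Z)\ne\emptyset$. There is a free minimal zero-dimensional system $X$ with $\mathcal M(X)\cong\mathcal M(Z)$.*

*Proof.* Take $(B,\beta)$ from Lemma 4 and a basis $(\mathcal U_n)_{n\geq1}$ of open sets of $B\times\mathfrak C^G$. Starting from $I_0=\emptyset$, we define increasing clopen sets $I_n\subseteq B$ and locally constant maps $p_n:I_n\to\mathfrak C$, each extending the preceding one. Put
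$$Y_n=\{(b,w):w(g)=p_n(gb)\text{ whenever }gb\in I_n\}.$$

If $\mathcal U_n$ misses $Y_{n-1}$, change nothing and put $J_n=\emptyset$. Otherwise choose $(b_n,w_n)\in\mathcal U_n\cap Y_{n-1}$. Choose a finite $J_n$ and a clopen $C_n\ni b_n$ such that $\mathcal U_n$ contains all $(b,w)$ with $b\in C_n$ and $w|_{J_n}=w_n|_{J_n}$. Shrink $C_n$ so that:

- Lemma 7 applies, and $\beta(J_nC_n)\le2^{-n-1}$;
- the sets $gC_n$, $g\in J_n$, are disjoint, and $\mathbf 1_{I_{n-1}}$ and $p_{n-1}$ (where defined) are constant on each of them.

Put $I_n=I_{n-1}\cup J_nC_n$, and let $p_n=w_n(g)$ on $gC_n$.

Let $Y=\bigcap_nY_n$, $I=\bigcup_nI_n$ and $p=\bigcup_np_n$. If $\mathcal U_n$ meets $Y$, it contains every point of $Y$ over $C_n$. Each nonempty closed invariant subset of $Y$ projects onto $B$, and so meets $\mathcal U_n$. Thus $Y$ is minimal. It is free because $B$ is.

Choose continuous functions $f_k:Z\to[0,1]$ whose span is dense in $C(Z)$. Define a kernel $\kappa$ from $B\times Z$ to $Y$ as follows. Given $(b,z)$, keep $b$, and put $w(g)=p(gb)$ when $gb\in I$. Choose all the remaining bits $w(g)_k$ independently, equal to $1$ with probability $f_k(gz)$.

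This kernel is tempered, by independence. Suppose that $f\in C(Y)$ depends only on $b$ and $w|_W$, with $W$ finite. Outside $W^{-1}L_{n+1}\times Z$, the function $\kappa(f)$ agrees with the continuous function obtained by using $(I_n,p_n)$ in place of $(I,p)$, after extending $f$ to a function of $b$ and $w|_W$ on $B\times\mathfrak C^G$. So $\kappa$ is tame by Lemma 7.

Two applications of Lemma 6 show that $F=\{(\beta\times\mu)\kappa:\mu\in\mathcal M(Z)\}$ is stable and is a continuous affine image of $\mathcal M(Z)$. The parametrization is injective, because $\beta(B\setminus I)\ge1/2$ and
$$\int\mathbf 1_{B\setminus I}(b)\,w(e)_k\;d\big((\beta\times\mu)\kappa\big)=\beta(B\setminus I)\,\mu(f_k).$$
Apply Proposition 5 to $Y$ and $F$. ∎

For amenable groups we use two known results.

- If an amenable group acts freely on a Cantor set, every closed face of its simplex of invariant measures is affinely homeomorphic to the simplex of a free minimal Cantor system [FH2, Theorem 1.2 and the concluding section, which uses FH1].
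- A metrizable simplex with more than one point and with dense extreme points contains an affinely homeomorphic copy of every metrizable simplex as a closed face [LOS].

**Proposition 12.** *If $G$ is amenable, every metrizable Choquet simplex is affinely homeomorphic to $\mathcal M(X)$ for a free minimal zero-dimensional system $X$.*

*Proof.* Take $(B,\beta)$ from Lemma 4. Let $\mathcal P$ be the closed face of $\mathcal M(B\times\{0,1\}^G)$ consisting of the measures that project to $\beta$. It has more than one point, so it suffices to show that its ergodic measures are dense.

Let $\mu_0,\mu_1\in\mathcal P$ be ergodic, and let $(b,y_0,y_1)$ have the law of an ergodic joining of them over $B$. Independently, let $(\omega(g))_{g\in G}$ be i.i.d. standard Gaussians. For a right Følner sequence $(F_n)$, put $y(g)=y_1(g)$ if $\sum_{h\in F_n}\omega(hg)>0$, and $y(g)=y_0(g)$ otherwise. The law of $(b,y)$ lies in $\mathcal P$. It is ergodic, since Bernoulli shifts are mixing, and it tends to $(\mu_0+\mu_1)/2$ as $n\to\infty$. The closure of the set of ergodic measures in $\mathcal P$ is therefore convex. By the Krein–Milman theorem it is $\mathcal P$. ∎

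## 4. Coding by two symbols

### 4.1. Markers

The following hierarchy is in the spirit of Gao, Jackson and Seward [GJS]. As in their work, the point is that the number of bits available at a marker exceeds the logarithm of the size of the gaps between markers. We use the same letter for a clopen set and its preimages under morphisms.

**Lemma 13.** *Let $X$ be a free minimal zero-dimensional system and let $c>0$. There are clopen sets $A_n\subseteq X$, finite sets $T_n\ni e$ with $T_nx\cap A_n\neq\emptyset$ for all $x$, and integers $b_n\ge c\log_2(2|T_n|)$, with the following property.*

*Let $X'\to X$ be a morphism, with $X'$ minimal and $\mathcal M(X')\neq\emptyset$. Let $f_n$ be continuous maps from $A_n\subseteq X'$ to $\{0,1\}^{b_n}$. Then there is a minimal system $X''\subseteq X'\times\{0,1\}^G$ whose projection to $X'$ is faithful and such that, for $(x,y)\in X''$ and every $n$, the configuration $y$ determines whether $x\in A_n$ and, if so, the value $f_n(x)$.*

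*Proof.* *The initial level.* Take disjoint two-element sets $P_0,P'\subseteq G$, and put $P_1=P_0\cup P'$. Choose $p\notin P_1P_1^{-1}P_1$ and let $P=P_0\cup\{p\}$. Then
$$Pg\subseteq P\cup P'\quad\Longrightarrow\quad g=e.\tag{4.1}$$
Indeed, some point of $P_0g$ lies in $P_1$, so $g\in P_1^{-1}P_1$. Then $pg\notin P_1$, so $pg=p$.

Choose a nonempty clopen $U_0$ such that the sets $PP^{-1}(P\cup P')u$, $u\in U_0$, are pairwise disjoint. We shall write $1$ on $PU_0$ and $0$ off $(P\cup P')U_0$. For $u\in U_0$, the two bits on $P'u$ encode a *label* of $u$ in the four-element set $\{0,1,*,\#\}$. By (4.1), whatever the labels are, $x\in U_0$ exactly when all points of $Px$ carry $1$. So $U_0$ and its labels can be read from the bits along an orbit.

*The higher levels.* Suppose that a nonempty clopen set $U_{n-1}$ has been defined. By minimality there is a finite ordered set $T\ni e$ with $Tx\cap U_{n-1}\ne\emptyset$ for all $x$. For an integer $b\geq n$, choose $g_1,\dots,g_{b+2}$ successively so that $\{e\},Tg_1,\dots,Tg_{b+2}$ are pairwise disjoint and $Tg_1Tg_2\cap Tg_1=\emptyset$. Let $\theta_i(x)$ be the first point of $Tg_ix$ in $U_{n-1}$. Put
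$$W=\{e\}\cup Tg_1Tg_2\cup\bigcup_iTg_i .$$
Choose a clopen $A_n\subseteq U_{n-1}$ such that the sets $Wa$, $a\in A_n$, are disjoint and $U_{n-1}\subseteq W^{-1}WA_n$. We may take $T_n=W^{-1}WT$. Since $|T_n|=O(b^2)$, a sufficiently large $b=b_n$ satisfies the required inequality. Put $U_n=\theta_2(A_n)\subseteq U_{n-1}$. This clopen set has measure at most $1/n$ for every invariant measure.

Now pass to $X'$ and label $U_{n-1}\setminus U_n$. For $a\in A_n$, give $a$ the label $*$, give $\theta_1(a)$ the label $\#$, and give $\theta_{i+2}(a)$ the $i$-th bit of $f_n(a)$. Give all other points of $U_{n-1}\setminus U_n$ the label $0$.

Whatever labels are put on $U_n$, a point $u\in U_{n-1}$ belongs to $A_n$ exactly when $u$ has label $*$ and $\theta_1(u)$ has label $\#$. To see this, suppose that $u\notin A_n$ has label $*$. Then $u=\theta_2(a)$ for some $a\in A_n$. The point $\theta_1(u)$ lies in $Wa$ and differs from both $u$ and $\theta_1(a)$. These are the only points of $Wa$ that can have label $\#$.

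Thus, along an orbit, $U_{n-1}$ and the labels determine $A_n$, $f_n$ and $U_n$. The bit we have defined is a continuous function on the complement of $P'\bigcap_nU_n$, a closed set which is null for all invariant measures. Lemma 3 gives $X''$. The decoding is valid at every point of $X''$, because it does not depend on the labels on $\bigcap_nU_n$. ∎

### 4.2. Recording a clopen set on sparse markers

For nonamenable groups, one bit at every site can be recovered from a few bits at each point of a sparse set. This phenomenon goes back to an example of Ornstein and Weiss [OW], and Bartholdi [Ba] used linear cellular automata to obtain a version for all nonamenable groups. We need a version that also preserves minimality and the simplex of invariant measures.

We use Bernshteyn's measurable Local Lemma [Be, Theorem 6.6] in the following form. Let $\mathbb F$ be a finite set with the uniform measure. Consider a countable shift-invariant family of events in $\mathbb F^G$, each depending on a given finite set of coordinates. Suppose that there are weights $\omega(\mathcal B)\in[0,1)$ with
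$$\mathbb P(\mathcal B)\le\omega(\mathcal B)\prod_{\mathcal B'}(1-\omega(\mathcal B')),$$
the product being over the other events that share a coordinate with $\mathcal B$. Then the set of configurations avoiding all the events carries an invariant measure that is a factor of the Bernoulli shift $[0,1]^G$.

Let $S\ni e$ be finite, put $d=|S|$, and fix a bijection $i:S\to\{0,\dots,d-1\}$. Put $Q=S^{-1}S$, and join $g,g'\in G$ when $g'\in Qg$. The words *connected* and *component* refer to this graph. If $E_j$ are the components of $E$, the sets $SE_j$ are disjoint. For a finite field $\mathbb F$, a configuration $\alpha\in\mathbb F^G$ and a finitely supported $u:G\to\mathbb F$, put
$$u^\alpha(h)=\sum_{s\in S}u(s^{-1}h)\,\alpha(h)^{i(s)}\qquad(0^0=1).$$

**Lemma 14.** *Suppose that $q=|\mathbb F|\ge48d^8$. Let $\Omega$ be the set of $\alpha\in\mathbb F^G$ such that, for every finitely supported $u$ with support $E$, the function $u^\alpha$ has at most $2|E|$ zeros in $SE$. Then $\Omega$ is a subshift, and it carries an invariant measure $\zeta$ that is a factor of a Bernoulli shift.*

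*Proof.* It is enough to consider $u$ with connected support $E$, say of size $t\geq1$. For $h\in SE$, the value $u^\alpha(h)$ is a nonzero polynomial of degree less than $d$ in $\alpha(h)$. So the event $\mathcal B_u$ that the condition fails depends only on $\alpha|_{SE}$, and
$$\mathbb P(\mathcal B_u)\le\binom{dt}{2t}(d/q)^{2t}\le(2d^4/q^2)^t .$$
Give it weight $(12d^4q)^{-t}$. At most $(3d^2)^r$ connected sets of size $r$ contain a given point. The events sharing a coordinate with $\mathcal B_u$ have supports meeting $QE$, so their total weight is at most
$$d^2t\sum_{r\ge1}(3d^2q)^r(12d^4q)^{-r}\le t/3 .$$
The product in the Local Lemma is thus at least $4^{-t/3}\geq2^{-t}$. Finally, $2d^4/q^2\le(24d^4q)^{-1}$ by the assumption on $q$. ∎

**Proposition 15.** *For nonamenable $G$ there is a constant $c=c(G)$ with the following property. Let $X$ be a free minimal zero-dimensional system with $\mathcal M(X)\neq\emptyset$, and let $A,V\subseteq X$ be clopen. Let $T\ni e$ be finite with $Tx\cap A\ne\emptyset$ for all $x$, and let $b\ge c\log_2(2|T|)$ be an integer.*

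*Then there are a minimal zero-dimensional system $X'$, a faithful morphism $X'\to X$, and a continuous map $f$ from $A\subseteq X'$ to $\{0,1\}^b$ such that, for $x'\in X'$, the set $A_{x'}$ and the values $f(gx')$, $g\in A_{x'}$, determine whether $x'\in V$.*

*Proof.* Put $S=TS_0^k$, with $k=\lceil\log_2(4|T|)\rceil$. Each point $g\in S_0^kE$ has a point of $A_x$ in $Tg$, and each point of $A_x$ arises in this way at most $|T|$ times. So (2.1) gives
$$|SE\cap A_x|\ge4|E|\qquad(x\in X,\ E\subseteq G\text{ finite}).\tag{4.2}$$
Take a field $\mathbb F$ of characteristic $2$ with $48d^8\le|\mathbb F|<96d^8$. Since $d\le|T||S_0|^k$, we can choose $c$, depending only on $S_0$, so that $|\mathbb F|^2\le2^b$.

Let $Y_0$ be the set of $(x,a,y)\in X\times\mathbb F^G\times\mathbb F^G$ such that $a$ and $y$ vanish off $A_x$ and
$$\sum_{s\in S}a(sg)^{i(s)}\,y(sg)=\mathbf 1_V(gx)\qquad\text{for all }g\in G.\tag{4.3}$$
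We shall find a minimal $Y\subseteq Y_0$ and a stable $F\subseteq\mathcal M(Y)$ that projects bijectively onto $\mathcal M(X)$. Proposition 5 then gives $X'$. Because of (4.3), we can take for $f$ a binary code of $(a(e),y(e))$.

*Step 1: prescribing symbols on islands.* Put $\lambda_n=3+2^{-n}$. We construct increasing clopen sets $I_n\subseteq X$ and locally constant maps $p_n$ from $O_n=A\cap SI_n$ to $\mathbb F^2$, each extending the preceding one, such that for all $x$:

- **(C1)** equation (4.3) holds at every $g\in(I_n)_x$ when $(a,y)(h)=p_n(hx)$ on $(O_n)_x$ and $(a,y)=0$ off $A_x$;
- **(C2)** $|SE\cap(A\setminus O_n)_x|\ge\lambda_n|E|$ for every finite $E\subseteq G\setminus(I_n)_x$.

By (4.2) we can start with $I_0=\emptyset$. Let $Y_n$ be the set of points of $Y_0$ with $(a,y)(h)=p_n(hx)$ on $(O_n)_x$. Fix a basis $(\mathcal U_n)_{n\geq1}$ of open sets of $X\times\mathbb F^G\times\mathbb F^G$.

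If $\mathcal U_n$ misses $Y_{n-1}$, change nothing and put $J_n=\emptyset$. Otherwise take $(x_n,a_n,y_n)\in\mathcal U_n\cap Y_{n-1}$. Choose a finite $W$ such that $\mathcal U_n$ contains all $(x,a,y)$ with $x$ near $x_n$ and $(a,y)=(a_n,y_n)$ on $W$. Write $H=(I_{n-1})_{x_n}$ and $M=(A\setminus O_{n-1})_{x_n}$. Among the finite sets $J$ with $W\setminus H\subseteq J\subseteq G\setminus H$, choose $J=J_n$ minimizing
$$|SJ\cap M|-\lambda_n|J| .$$
(This is the self-sufficient closure of Hrushovski [H].) A minimizer exists, since by (C2) the quantity is at least $2^{-n}|J|$. Comparing $J$ with $J\cup E$ gives
$$|(SE\setminus SJ)\cap M|\ge\lambda_n|E|\qquad\text{for finite }E\subseteq G\setminus(H\cup J).\tag{4.4}$$

Choose an integer $R\geq\max(1,2^n|SJ|)$. Take a clopen $C_n\ni x_n$ so small that Lemma 7 applies and the sets $gC_n$, $g\in W\cup SQ^RJ$, are disjoint. Require also that $p_{n-1}$ and the indicators of $A,V,I_{n-1},O_{n-1}$ be constant on each of these sets. Put $I_n=I_{n-1}\cup JC_n$, and let $p_n=(a_n,y_n)(g)$ on $gC_n$ for $g\in SJ\cap A_{x_n}$. Then $p_n$ extends $p_{n-1}$, and (C1) holds. Moreover, if $C_n$ is small enough, every point of $Y_n$ over $C_n$ lies in $\mathcal U_n$.

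It suffices to check (C2) for connected $E$. Say that $E$ *touches* $h\in(C_n)_x$ if $SE$ meets $SJh$, or equivalently if $E$ meets $QJh$. The sets $Q^RJh$, $h\in(C_n)_x$, are disjoint. There are two cases.

- Suppose that $E\subseteq Q^RJh$ for some $h$ that it touches. Then it touches no other, and (C2) is (4.4) applied to $Eh^{-1}$.
- Otherwise, by connectedness, $E$ has at least $R$ points in $Q^RJh$ for every $h$ that it touches. So it touches at most $|E|/R$ of them. Passing from $O_{n-1}$ to $O_n$ then removes at most $|SJ||E|/R\le2^{-n}|E|$ points from the set counted in (C2).

Since $\lambda_{n-1}-\lambda_n=2^{-n}$, this completes the induction.

Put $Y=\bigcap_nY_n$, and let $I,O,p$ be the unions of the $I_n,O_n,p_n$. Step 2 will show that $Y\ne\emptyset$. It is then minimal, by the argument in Proposition 11.

*Step 2: a kernel from $X\times\Omega$ to $Y$.* Take $(\Omega,\zeta)$ from Lemma 14, fix $(x,\alpha)\in X\times\Omega$, and now write $M=(A\setminus O)_x$. Prescribe $(a,y)$ by $p$ on $O_x$, by zero off $A_x$, and put $a=\alpha$ on $M$. By (C1), equation (4.3) holds on $I_x$. The remaining equations form a linear system
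$$\mathcal L(y|_M)=r,\qquad\mathcal L:\mathbb F^M\to\mathbb F^{G\setminus I_x}.$$
The transpose of $\mathcal L$ acts on finitely supported functions by $\mathcal L^*u=u^\alpha|_M$. Condition (C2) passes to the limit with constant $3$. Together with the definition of $\Omega$, it gives
$$|\operatorname{supp}\mathcal L^*u|\ge|\operatorname{supp}u|.\tag{4.5}$$
So $\mathcal L^*$ is injective. Every finite subsystem of equations is therefore solvable, and so is the whole system, by compactness. The solutions form a coset of the compact group $\ker\mathcal L$. Let $\kappa_{x,\alpha}$ be the law of $(x,a,y)$ when $y|_M$ has the Haar distribution on this coset. This construction is equivariant.

*Step 3: the kernel is tame.* For finitely supported $v:M\to\mathbb F$, let $\chi_v(y)=(-1)^{\operatorname{Tr}\langle v,y\rangle}$, where $\operatorname{Tr}:\mathbb F\to\mathbb F_2$ is the trace. Its mean is $(-1)^{\operatorname{Tr}\langle u,r\rangle}$ if $v=\mathcal L^*u$, and zero if $v\notin\operatorname{im}\mathcal L^*$.

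Suppose that $v=\mathcal L^*u$ is supported in a finite set $W$. By (4.5), $|\operatorname{supp}u|\le|W|$. The restrictions of $u$ to the components of its support have nonzero images under $\mathcal L^*$, with disjoint supports. So each component meets $S^{-1}W$, and $\operatorname{supp}u\subseteq Q^{|W|}S^{-1}W$.

By Fourier expansion, the law of $(a,y)|_W$ therefore depends only on the values of $\alpha(g)$, $\mathbf 1_A(gx)$, $\mathbf 1_V(gx)$, $\mathbf 1_I(gx)$ and $p(gx)$ for $g$ in a finite set determined by $W$. In particular, $\kappa$ is Borel. The same construction with $(I_n,p_n)$ in place of $(I,p)$ gives a law that is locally constant in $(x,\alpha)$. The two laws agree unless $x$ lies in one of a fixed finite number of translates of $L_{n+1}$. Lemma 7 now gives tameness.

*Step 4: the kernel is tempered.* The functions $\chi_v$, with one $v$ from each nonzero class modulo $\operatorname{im}\mathcal L^*$, form an orthonormal basis of the functions of mean zero in $L^2(\kappa_{x,\alpha})$. Changing the representative of a class only changes the sign.

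Each class has only finitely many representatives with support of minimal size. Indeed, let $v$ and $v+\mathcal L^*u$ be two of them. Then $|\operatorname{supp}u|\le2|\operatorname{supp}v|$ by (4.5). Every component of $\operatorname{supp}u$ meets $S^{-1}\operatorname{supp}v$, since otherwise deleting that component from $u$ would give a representative with smaller support. This leaves finitely many possibilities for $u$.

Assign to each nonzero class the union $D$ of the supports of these representatives. It is a nonempty finite set, and the assignment is Borel and equivariant. Let $\mathcal H_D$ consist of the functions that lie, fibrewise, in the span of the classes assigned to $D$. This is the required decomposition.

By Lemma 6, applied twice, $F=\{(\mu\times\zeta)\kappa:\mu\in\mathcal M(X)\}$ is stable. The measure $(\mu\times\zeta)\kappa$ projects to $\mu$, so $F$ projects bijectively onto $\mathcal M(X)$. ∎

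## 5. Proofs of the main theorems

*Proof of Theorem 1.* By Proposition 11, there is a free minimal zero-dimensional system $X_0$ with $\mathcal M(X_0)\cong\mathcal M(Z)$. Apply Lemma 13 to $X_0$ with the constant $c$ of Proposition 15, obtaining $A_n$, $T_n$ and $b_n$.

We construct faithful morphisms $X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots$. At step $n$, apply Proposition 15 to $X_{n-1}$, $A_n$, $T_n$, $b_n$ and a clopen set $V_n\subseteq X_{n-1}$, obtaining $X_n$ and $f_n$. By a diagonal enumeration, we arrange that every clopen subset of every $X_m$ pulls back to some $V_n$.

The inverse limit $X'$ is free and minimal, and $X'\to X_0$ is faithful. The sets $V_n$ separate its points. Lemma 13 gives a minimal system $X''\subseteq X'\times\{0,1\}^G$ with $\mathcal M(X'')\cong\mathcal M(Z)$.

For $(x,y)\in X''$, the configuration $y$ determines each set $(A_n)_x$ and the values $f_n(gx)$ on it. Hence it determines whether $x\in V_n$ for every $n$, and so it determines $x$. The projection to $\{0,1\}^G$ is therefore a conjugacy from $X''$ onto a free minimal subshift. ∎

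*Proof of Theorem 2.* Clearly (1) implies (2), and (2) implies (3) by [GW1]. Assume (3).

Suppose first that $G$ is nonamenable. If $K$ is a Bauer simplex, it is the simplex of the trivial action on its compact set of extreme points. Otherwise $G$ does not have property (T), and Proposition 10 realizes $K$. In both cases Theorem 1 gives (1).

Suppose now that $G$ is amenable, and take $X$ with $\mathcal M(X)\cong K$ from Proposition 12. Apply Lemma 13 with $c=3$. Enumerate the clopen subsets of $X$ as $(V_n)$, and $G\setminus\{e\}$ as $(s_n)$. We record two pieces of information at each $a\in A_n$.

- Order $T_n$, and let $\tau_n(x)$ be the first point of $T_nx$ in $A_n$. Record $m_n(a)=|\{x\in V_n:\tau_n(x)=a\}|$, an integer between $0$ and $|T_n|$.
- Take a continuous colouring of $X$ with $2|T_n|+1$ colours that distinguishes $x$ from $ts_nt^{-1}x$ for all $x\in X$ and $t\in T_n$. Record the colour of $a$.

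There are at most $(2|T_n|)^3\le2^{b_n}$ possible records, so they define a continuous map $f_n:A_n\to\{0,1\}^{b_n}$. Let $X''\subseteq X\times\{0,1\}^G$ be given by Lemma 13, with $X'=X$. Its projection $Y\subseteq\{0,1\}^G$ is a minimal subshift.

By amenability, $\mathcal M(X'')\to\mathcal M(Y)$ is onto. For every $\mu\in\mathcal M(X)$, invariance gives
$$\mu(V_n)=\int_{A_n}m_n\,d\mu .$$
On $X''$, the function $m_n\mathbf 1_{A_n}$ depends only on $y$, and $X''\to X$ is faithful. Hence $\mathcal M(X'')\to\mathcal M(Y)$ is also injective, and $\mathcal M(Y)\cong K$.

Finally, suppose that $(x,y)\in X''$ and $s_ny=y$. Choose $t\in T_n$ with $tx\in A_n$. Since $ts_ny=ty$, the point $ts_nx$ also lies in $A_n$ and has the same colour as $tx$. This is impossible, because $ts_nx=(ts_nt^{-1})tx$. So $Y$ is free. ∎

A topological orbit equivalence induces an affine homeomorphism between the simplices of invariant measures, and there are continuum many pairwise non-isomorphic metrizable Bauer simplices. Theorem 2 thus has the following consequence.

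**Corollary 16.** *Every infinite countable group $G$ has a free, minimal, uniquely ergodic subshift of $\{0,1\}^G$. It also has continuum many free minimal subshifts of $\{0,1\}^G$, each with an invariant measure, no two of which are topologically orbit equivalent.*
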